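\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\DeclareMathOperator{\dv}{div}

\title{Global classical solutions and final states of viscous gaseous stars with physical vacuum for arbitrary spherically symmetric large initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Does a viscous star that starts far from equilibrium stay smooth, and what becomes of it? We answer both questions for the spherically symmetric free boundary problem of the three-dimensional Navier--Stokes--Poisson equations with viscosities $\mu=\rho$, $\lambda=0$ and pressure $\rho^\gamma$, $\frac43<\gamma<3$. The gas contains its center and meets the surrounding vacuum along a physical vacuum boundary. For initial data of any mass and any size there is a unique global solution, classical up to the moving surface. Every such solution splits into a Lane--Emden star and an envelope that escapes to infinity, where either part may be empty. If the initial energy is negative, a star remains, its mass has an explicit lower bound, and the density is bounded uniformly in time. Partial loss of mass does occur. The proof rests on a maximum principle for the mass primitive of the effective velocity, and on a bound for the mass of a thin atmosphere by the viscous dissipation.
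\end{abstract}

\tableofcontents

\section{Introduction}
A viscous gaseous star occupying a moving region $\Omega(t)\subset\R^3$ is described by the Navier--Stokes--Poisson system
\begin{equation}\label{NSP}
\left\{
\begin{aligned}
&\rho_t+\dv(\rho\mathbf u)=0&&\text{in }\Omega(t),\\
&\rho(\mathbf u_t+\mathbf u\cdot\nabla\mathbf u)+\nabla\rho^\gamma
=\dv(\mu\mathcal D\mathbf u)+\nabla(\lambda\dv\mathbf u)-\rho\nabla\Phi&&\text{in }\Omega(t),\\
&\Delta\Phi=\rho,\qquad \Phi(\infty)=0&&\text{in }\R^3,
\end{aligned}
\right.
\end{equation}
where $\mathcal D\mathbf u$ is the symmetric part of $\nabla\mathbf u$. The density vanishes outside $\Omega(t)$, and the surface moves with the gas. The radial equilibria are the Lane--Emden stars. Near their surface, $\rho^{\gamma-1}$ is comparable to the distance to the vacuum. This behavior is called a physical vacuum.

The known global theory of smooth stars is perturbative. Local solutions were constructed by Jang \cite{Jang} for constant viscosities, and by Wang--Zhang--Zhu \cite{WZZ} for degenerate viscosities and $\gamma>\frac43$. Zhang--Fang \cite{ZF} studied weak solutions near a steady state. Luo--Xin--Zeng \cite{LXZ1,LXZ2} proved that Lane--Emden stars with $\frac43<\gamma<2$ attract small radial perturbations, and Cao \cite{Cao} treated perturbations of expanding Goldreich--Weber stars. For large data, Duan--Li \cite{DL} obtained weak solutions, and Ducomet--Zlotnik \cite{DZ} studied stabilization around a hard core.

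Large smooth flows through the center have recently become accessible when the viscosities satisfy the relation $\lambda=\rho\mu'-\mu$ associated with the Bresch--Desjardins (BD) entropy \cite{BD}. For the Navier--Stokes equations this is due to Huang--Meng--Zhang \cite{HMZ} and Chen--Zhang--Zhu \cite{CZZ1}; see also \cite{GH,LL}. The corresponding vacuum free boundary problem was solved by Chen--Zhang--Zhu \cite{CZZ2}. Fan--Huang--Lei \cite{FHL} included the Poisson force. For $\mu=\rho$ and $\frac43<\gamma<3$, among other cases, they obtained global classical solutions for a gas of strictly positive density enclosed in a rigid ball. Their bounds depend on the time interval.

The papers \cite{FHL,CZZ2,WZZ} are the closest to ours. We treat the star itself, with no container, no hard core and no restriction on the size of the data, and we determine its final state. To our knowledge, neither global regularity nor the final state was known in this setting. We take
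\[
\mu(\rho)=\rho,\qquad\lambda(\rho)=0 .
\]
For $\rho=\rho(r,t)$, $\mathbf u=u(r,t)\mathbf x/r$ and $\Omega(t)=B_{R(t)}$, the system becomes
\begin{equation}\label{rad}
\left\{
\begin{aligned}
&\rho_t+(\rho u)_r+\frac2r\rho u=0,\\
&\rho(u_t+uu_r)+(\rho^\gamma)_r=\Big(\rho\Big(u_r+\frac{2u}r\Big)\Big)_r-\frac{2u}r\rho_r-\frac{\rho\,m}{r^2},
\end{aligned}
\right.
\qquad m(r,t)=\int_0^r\rho s^2\,ds,
\end{equation}
with the boundary and initial conditions
\begin{equation}\label{bc}
u(0,t)=0,\quad\rho(R(t),t)=0,\quad R'(t)=u(R(t),t),\quad(\rho,u,R)|_{t=0}=(\rho_0,u_0,R_0).
\end{equation}
We omit the factor $4\pi$ in masses and energies.

\section{Main results}
We use the following spaces, with the $C^0$ and $C^2$ norms respectively:
\begin{gather*}
\X=\{v\in C[0,R_0]:v(0)=0\},\\
\Y=\{v\in C^2[0,R_0]:v(0)=v''(0)=v'(R_0)=0\}.
\end{gather*}

\begin{defi}[Admissible data]
The data are admissible if $u_0\in\Y$ and $\theta_0=\rho_0^{\gamma-1}$ satisfies
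\[
\theta_0\in C^1[0,R_0],\quad\theta_0>0\ \text{on }[0,R_0),\quad\theta_0'(0)=\theta_0(R_0)=0,\quad\theta_0'(R_0)<0 .
\]
Their mass and energy are
\[
M=\int_0^{R_0}\rho_0r^2\,dr,\qquad
E_0=\int_0^{R_0}\Big(\frac{u_0^2}2+\frac{\theta_0}{\gamma-1}-\frac{m(r,0)}r\Big)\rho_0r^2\,dr .
\]
\end{defi}

The conditions at the origin say that $\rho_0$ is $C^1$ and $\mathbf u_0$ is $C^2$ there. The condition $u_0'(R_0)=0$ is necessary for the acceleration to be bounded; see \eqref{mom}.

\begin{defi}[Classical solution]
A solution of \eqref{rad}--\eqref{bc} is classical on $[0,T]$ if its flow, given by $\eta_t=u(\eta,t)$ and $\eta(y,0)=y$, satisfies
\[
\eta-y\in C^1([0,T];\Y)\cap C^2([0,T];\X),\qquad\eta_y>0\ \text{ on }[0,R_0]\times[0,T].
\]
\end{defi}

For such a solution $R\in C^2$. The functions $\rho^{\gamma-1}$ and $\mathbf u$, their first derivatives, and $\nabla^2\mathbf u$ are continuous up to the moving surface. The stress vanishes on the surface.

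\subsection{Global classical solutions}
\begin{thm}\label{T1}
Let $\frac43<\gamma<3$. For all admissible data, \eqref{rad}--\eqref{bc} has a unique global classical solution. For every $T>0$,
\[
C(T)^{-1}\rho_0(y)\le\rho(\eta(y,t),t)\le C(T)\rho_0(y)\quad\text{on }[0,R_0]\times[0,T].
\]
The physical vacuum persists, with $(\rho^{\gamma-1})_r(R(t),t)=\theta_0'(R_0)\,(R_0/R(t))^{2\gamma-2}$.
\end{thm}

\subsection{The final state}
We recall some classical facts \cite[Chapter IV]{Ch}. For $\gamma>\frac43$ and each central density, the hydrostatic equation $(\rho^\gamma)_r=-\rho m/r^2$ has exactly one regular solution, and this solution reaches zero at a finite radius. By scaling, there is exactly one such Lane--Emden star $\bar\rho_a$ of each mass $a>0$. Its radius and energy are
\[
\bar R_a=\bar R_1\,a^{\frac{\gamma-2}{3\gamma-4}},\qquad
\bar E_a=-e_\gamma\,a^{\frac{5\gamma-6}{3\gamma-4}},\qquad e_\gamma>0 .
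\]
We set $\bar\rho_0=0$ and $\bar E_0=0$, and extend all densities by zero. We write $r(x,t)$ for the radius of the sphere that encloses mass $x$, and $\bar r_a(x)$ for the same radius in $\bar\rho_a$.

\begin{thm}\label{T2}
For each solution of Theorem \ref{T1} there is a number $M_\infty\in[0,M]$ such that the following hold as $t\to\infty$.
\begin{enumerate}
\item[(i)] $r(x,t)\to\bar r_{M_\infty}(x)$ for $0<x<M_\infty$, and $r(x,t)\to\infty$ for $M_\infty<x\le M$.
\item[(ii)] $\rho(t)\to\bar\rho_{M_\infty}$ in $L^p(\R^3)$ for $1<p<\gamma$.
\item[(iii)] $r(\cdot,t)/t$ converges in $L^1(0,M)$ to a nondecreasing function $v_\infty$, and
\begin{equation}\label{finalE}
\bar E_{M_\infty}+\frac12\int_0^Mv_\infty^2\,dx\le E_0 .
\end{equation}
In particular, if $E_0<0$, then $M_\infty\ge(|E_0|/e_\gamma)^{\frac{3\gamma-4}{5\gamma-6}}>0$.
\item[(iv)] If $M_\infty>0$, then $\sup_{t\ge0}\|\rho(t)\|_{L^\infty}<\infty$ and (ii) holds for $1<p<\infty$. Moreover, for every $R'<\bar R_{M_\infty}$,
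\[
\|\rho(t)-\bar\rho_{M_\infty}\|_{L^\infty(B_{R'})}+\|\mathbf u(t)\|_{L^4(B_{R'})}\to0 .
\]
\end{enumerate}
\end{thm}

The escaping envelope cannot be dropped from this statement.

\begin{thm}\label{T3}
For every $\gamma\in(\frac43,3)$ there are admissible data with $E_0<0$ and $0<M_\infty<M$.
\end{thm}

\begin{rmk}
We do not assume that the BD entropy is finite. For $\gamma\ge2$ it is infinite at a physical vacuum.
\end{rmk}

\begin{rmk}
Spherical symmetry is used throughout. We obtain no rate of convergence, and we do not determine the limit of the outer radius $R(t)$ when $M_\infty=M$.
\end{rmk}

The proofs have four main steps.

\textbf{Step 1.} The effective velocity $w=u+(\log\rho)_r$ solves an ordinary differential equation along each particle path. Gravity drives this equation for all time, and the damping vanishes with the density. We therefore estimate the mass primitive of $w$. It obeys a maximum principle in which pressure dominates gravity because $\gamma>\frac43$. This gives $m\le Cr^2$ and $\rho\le Cr^{-2}$ for all time.

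\textbf{Step 2.} At the center we combine this maximum principle with weighted $L^4$ estimates of the kind used in \cite{HMZ,CZZ1,FHL}. Only the positive part of $w$ has to be estimated in $L^4$, and gravity has a good sign for it. The estimates close for $\gamma<3$.

\textbf{Step 3.} An ordinary differential equation for the density, obtained by integrating the stress as in Kazhikhov--Shelukhin \cite{KS}, shows that every limit point is a Lane--Emden star of some mass.

\textbf{Step 4.} That mass could still drift forever, through slow evaporation and accretion. We show that the mass in a fixed shell above the star is bounded \emph{linearly} by the dissipation (Lemma \ref{atm}). The mass flux through this shell is therefore integrable in time, and the limit is unique.

\section{Preliminary}
From now on the subscript $t$ denotes the derivative along particle paths. We label a particle by its initial radius $y$ or by its mass coordinate $x=\int_0^y\rho_0s^2ds\in[0,M]$. Put $r=\eta$ and
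\[
J=\frac{\eta^2\eta_y}{y^2},\quad\theta=\rho^{\gamma-1},\quad\sigma=r^2\rho,\quad g=\frac x{r^2},\quad q=(\log\rho)_r,\quad w=u+q .
\]
Then $\rho=\rho_0/J$ and $\partial_r=\eta_y^{-1}\partial_y=\sigma\partial_x$. The continuity equation is $\sigma_t=-\sigma u_r$, and the momentum equation is
\begin{equation}\label{mom}
u_t=u_{rr}+\Big(q+\frac2r\Big)u_r-\frac{2u}{r^2}+f,\qquad f=-\gamma\theta q-g .
\end{equation}
Since $q_t=-(u_r+2u/r)_r-qu_r$, we have
\begin{equation}\label{weq}
w_t=f=-\gamma\theta(w-u)-g .
\end{equation}
Let $d=R_0-y$ and $n=1/(\gamma-1)$. The function $q_0=\rho_0'/\rho_0$ is continuous on $[0,R_0)$, vanishes at $0$, and satisfies $d\,q_0\to-n$ as $d\to0$. Also
\begin{equation}\label{qJ}
\eta_yq=q_0-\frac{J_y}J .
\end{equation}

With $\zeta=\eta-y$, the problem takes the form
\begin{equation}\label{abs}
\zeta_t=u,\qquad u_t=L(\zeta)u+f(\zeta),\qquad L(\zeta)=\eta_y^{-2}A_0+B(\zeta),
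\end{equation}
where
\[
A_0v=v''+2\Big(\frac vy\Big)'+q_0v',\qquad
B(\zeta)v=-\frac2{\eta_y^2}\Big[\frac{\eta_{yy}}{\eta_y}v'+\Big(\log\frac\eta y\Big)_y\Big(1+\frac{y\eta_y}\eta\Big)\frac vy\Big].
\]
For $v\in\Y$, the functions $(v/y)'=\int_0^1sv''(sy)\,ds$ and $q_0v'$ belong to $\X$. So does $\theta_0q_0=n\theta_0'$. Hence, on sets where $\|\zeta\|_\Y$ and $1/\eta_y$ are bounded, the maps $\zeta\mapsto L(\zeta)\in\mathcal L(\Y,\X)$ and $\zeta\mapsto f(\zeta)\in\X$ are bounded and Lipschitz, and $\|B(\zeta)v\|_\X\le C\|v\|_{C^1}$. The space $\Y$ is dense in $\X$.

We use the Sobolevskii--Tanabe theorem in the following form; see \cite[Chapter 6]{Lu}.

\begin{lema}\label{ST}
Let $L\in C^{1/2}([0,T];\mathcal L(\Y,\X))$. Suppose that for $\operatorname{Re}z\ge z_0$ and all $t$, the operator $z-L(t)$ is bijective and
\begin{equation}\label{res}
|z|\,\|v\|_\X+\|v\|_\Y\le C_0\|(z-L(t))v\|_\X .
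\end{equation}
Then $L$ has an evolution operator $\mathcal U(t,s)$ with
\[
\|\mathcal U(t,s)\|_{\X\to\X}+\|\mathcal U(t,s)\|_{\Y\to\Y}+(t-s)\|\mathcal U(t,s)\|_{\X\to\Y}\le C .
\]
For $v_0\in\Y$ and $k\in C^{1/2}([0,T];\X)$, the problem $v_t=Lv+k$, $v(0)=v_0$, has a unique solution in $C([0,T];\Y)\cap C^1([0,T];\X)$, and
\[
\sup_t\|v\|_\Y\le C\big(\|v_0\|_\Y+\|k\|_{C^{1/2}([0,T];\X)}\big).
\]
Every solution in this class with continuous $k$ satisfies Duhamel's formula. The constant $C$ depends only on $z_0$, $C_0$, the $C^{1/2}$ norm of $L$ and an upper bound for $T$.
\end{lema}

\begin{lema}\label{sect}
Let $K\ge1$ and $L=aA_0+B$, where $K^{-1}\le a\le K$, $|a'|\le K$ and $\|Bv\|_\X\le K\|v\|_{C^1}$. Then $z-L$ is bijective and satisfies \eqref{res} for $\operatorname{Re}z\ge z_0$, with $z_0$ and $C_0$ depending only on $K$, $\gamma$ and $\rho_0$.
\end{lema}
\begin{proof}
Let $\chi$ be smooth, equal to $1$ near $0$ and to $0$ near $R_0$. Set
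\[
\tilde Av=\rho_0^{-1}\big(\rho_0(v'+2\chi v/y)\big)'.
\]
For $k\in\X$, the equation $\tilde Av=k$ in $\Y$ is equivalent to
\[
v'+\frac{2\chi v}y=h:=-\frac1{\rho_0}\int_y^{R_0}\rho_0k\,ds .
\]
We have $h'=k-q_0h$, and $h/d\to-k(R_0)/(n+1)$ as $d\to0$. Thus $h\in C^1[0,R_0]$ and $h'(0)=h(R_0)=0$. The first-order equation has exactly one bounded solution. It equals $y\int_0^1s^2h(sy)\,ds$ near $0$ and belongs to $\Y$. So $\tilde A:\Y\to\X$ is an isomorphism. Since $\|(A_0-\tilde A)v\|_\X\le C\|v\|_{C^1}$, the operator $z-L$ is Fredholm of index zero, and interpolation gives
\begin{equation}\label{ell}
\|v\|_\Y\le C(\|Lv\|_\X+\|v\|_\X).
\end{equation}

It remains to prove $|z|\|v\|_\X\le C\|(z-L)v\|_\X$ for $\operatorname{Re}z\ge0$ and $|z|$ large. If this fails, there are $L_j$, $v_j$, $y_j$ and $z_j$ with $|z_j|\to\infty$ such that
\[
\|v_j\|_\X=|v_j(y_j)|=1,\qquad\|(z_j-L_j)v_j\|_\X=o(|z_j|).
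\]
By \eqref{ell}, $\|v_j\|_\Y\le C|z_j|$ and $\|v_j\|_{C^1}\le C|z_j|^{1/2}$. Dilate the variable by the factor $|z_j|^{1/2}$. A subsequence converges in $C^1_{\rm loc}$ to a bounded function $v(\xi)\not\equiv0$. According to the position of $y_j$, it solves one of the problems
\begin{align*}
v''&=\omega v&&\text{on }\R,\\
v''+2(v/\xi)'&=\omega v,\quad v(0)=0&&\text{on }(0,\infty),\\
v''+nv'/\xi&=\omega v,\quad v'(0)=0&&\text{on }(0,\infty),
\end{align*}
where $\omega\ne0$ and $\operatorname{Re}\omega\ge0$. Their solutions are spanned by $e^{\pm\sqrt\omega\,\xi}$, by $\xi^{-1/2}I_{3/2}(\sqrt\omega\,\xi)$, and by $\xi^{(1-n)/2}I_{(n-1)/2}(\sqrt\omega\,\xi)$ respectively, where $I_\nu$ is the modified Bessel function. As $\operatorname{Re}\sqrt\omega>0$, no nonzero solution is bounded. This is a contradiction.
\end{proof}

\begin{lema}[Local existence]\label{loc}
Let $\zeta_0,u_0\in\Y$ with $1+\zeta_0'>0$. Then \eqref{abs} has a unique solution $\zeta\in C^1([0,T];\Y)\cap C^2([0,T];\X)$ with these data and with $\eta_y>0$. The time $T>0$ depends only on $\gamma$, $\rho_0$ and upper bounds for $\|\zeta_0\|_\Y$, $\|u_0\|_\Y$ and $(1+\zeta_0')^{-1}$.
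\end{lema}
\begin{proof}
Let $\mathcal Z$ be the set of $N$-Lipschitz maps $\zeta:[0,T]\to\Y$ with $\zeta(0)=\zeta_0$. It is closed in $C([0,T];\Y)$. Given $\zeta\in\mathcal Z$, solve the second equation of \eqref{abs} for $u$, and map $\zeta$ to $\zeta_0+\int_0^tu\,ds$. If $NT^{1/2}\le1$ and $NT$ is small, Lemmas \ref{ST} and \ref{sect} bound $\|u\|_\Y$ independently of $N$. So $\mathcal Z$ is mapped into itself for large $N$ and small $T$.

For $\zeta^1,\zeta^2\in\mathcal Z$, let $L^i$, $f^i$, $u^i$ be the corresponding quantities and $v=\int_0^t(u^1-u^2)\,ds$. Integration in time gives $v_t=L^1v+k$, where
\[
k(t)=\int_0^t\big((L^1-L^2)u^2+f^1-f^2\big)\,ds-\int_0^tdL^1(s)\,v(s)
\]
and the last term is a Stieltjes integral. The function $k$ vanishes at $0$ and is Lipschitz in $\X$, with constant $C_N\sup_t(\|\zeta^1-\zeta^2\|_\Y+\|v\|_\Y)$. Therefore
\[
\sup_t\|v\|_\Y\le C_NT^{1/2}\sup_t\big(\|\zeta^1-\zeta^2\|_\Y+\|v\|_\Y\big).
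\]
For small $T$ the map is a contraction. Every solution lies in $\mathcal Z$ for some $N$, which gives uniqueness.
\end{proof}

\section{Global classical solutions}
Let $T^*$ be the maximal existence time, and let $T<T^*$. The constants $c,C>0$ depend on $\gamma$ and the data. They do not depend on $T$ unless this is indicated.

In the mass coordinate, \eqref{mom} reads
\begin{equation}\label{cons}
u_t=-\Sigma_x+\frac{2\theta}r-\frac{2u}{r^2}-g,\qquad
\Sigma:=\sigma(\theta-u_r)=\sigma_t+\theta\sigma ,
\end{equation}
and $\Sigma$ vanishes at $x=0$ and $x=M$. For a test function $\psi(x,t)$ we obtain
\begin{equation}\label{test}
\frac d{dt}\int_x^M\psi u\,dx'=(\psi\Sigma)(x,t)+\int_x^M\Big[\psi_tu+\psi_r(\theta-u_r)+\psi\Big(\frac{2\theta}r-\frac{2u}{r^2}-g\Big)\Big]dx' .
\end{equation}

\subsection{A priori estimates: lower-order estimates}
\begin{lema}\label{en}
Let $D(t)=\int_0^M(u_r^2+2u^2/r^2)\,dx$. Then
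\[
\sup_{t\le T}\int_0^M(u^2+\theta)\,dx+\int_0^TD\,dt\le C,
\]
where $C$ depends only on $\gamma$ and on upper bounds for $M$ and $E_0$.
\end{lema}
\begin{proof}
Multiplying \eqref{cons} by $u$ gives
\begin{equation}\label{eneq}
\int_0^M\Big(\frac{u^2}2+\frac\theta{\gamma-1}-\frac xr\Big)dx+\int_0^tD\,ds=E_0 .
\end{equation}
Let $\Theta=\int_0^M\theta\,dx=\int_0^R\rho^\gamma r^2dr$. H\"older's inequality gives $x\le\Theta^{1/\gamma}r^{3-3/\gamma}$, so
\[
\int_0^M\frac xr\,dx\le\Theta^{\frac1{3\gamma-3}}\int_0^Mx^{1-\frac\gamma{3\gamma-3}}\,dx\le C\Theta^{\frac1{3\gamma-3}} .
\]
Since $3\gamma-3>1$, Young's inequality completes the proof.
\end{proof}

We introduce
\[
Q=\int_0^r2s\rho\,ds=2\int_0^x\frac{dx'}r,\qquad\hat\rho=\frac Q{r^2},\qquad F=Q-\sigma=-\int_0^xq\,dx' .
\]
For $r>R(t)$ we take $\rho=0$ and $x=M$. The function $\hat\rho$ is an average of the density, and
\begin{equation}\label{hat}
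\hat\rho_r=-\frac{2F}{r^3},\qquad x\le\frac12r^3\hat\rho .
\end{equation}

\begin{lema}\label{mp}
For $t\le T$,
\begin{gather}
\hat\rho\le\frac Cr,\qquad x\le Cr^2,\qquad Q\le Cx^{1/2},\label{Qb}\\
F(x,t)\le Cx^{3/4}+2\sup_{s\le T}\Big|\int_0^xu(x',s)\,dx'\Big| .\label{Fb}
\end{gather}
\end{lema}
\begin{proof}
Let $\Lambda=1+\sup x^{-1/2}F_+$, where the supremum is over $(0,M]\times[0,T]$. It is finite because $q$ is bounded near the center. By \eqref{hat}, $-(\hat\rho^{1/2})_r\le\Lambda r^{-3/2}$. Integrating from $r$ to $\infty$ gives $\hat\rho\le4\Lambda^2/r$. Splitting the integral for $Q$ at a radius $\ell$, we find $Q\le4\Lambda^2\ell+2x/\ell$ for every $\ell>0$. Hence
\begin{equation}\label{QL}
\hat\rho\le4\Lambda^2/r,\qquad Q\le6\Lambda x^{1/2}.
\end{equation}

Now let
\[
A=-\int_0^xw\,dx'=F-\int_0^xu\,dx',\qquad\mathcal P=\int_0^r2s\rho^\gamma\,ds .
\]
By \eqref{weq} and an integration by parts,
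\begin{equation}\label{At}
A_t=r^2\rho^\gamma-\mathcal P+\int_0^xg\,dx' .
\end{equation}
For $x'\le x$ we have $x'/r(x')\le Q(x)/2$. Thus the last integral is at most $Q^2/4$.

Consider a point where $F>0$. Jensen's inequality gives $\mathcal P\ge r^2\hat\rho^\gamma$, and so
\[
\frac{r^2\rho^\gamma}{\mathcal P}\le\Big(\frac\rho{\hat\rho}\Big)^\gamma\le\frac\rho{\hat\rho}=1-\frac FQ .
\]
For $\ell=4x/Q$, the radii larger than $\ell$ contribute at most $Q/2$ to $Q$. By H\"older's inequality, $Q/2\le\mathcal P^{1/\gamma}\ell^{2-2/\gamma}$, that is, $\mathcal P\ge cx^{2-2\gamma}Q^{3\gamma-2}$. Therefore
\[
A_t\le-cFx^{2-2\gamma}Q^{3\gamma-3}+\tfrac14Q^2\qquad\text{where }F>0 .
\]
It follows that $A_t>0$ is possible only where $F\le Cx^{2\gamma-2}Q^{5-3\gamma}$.

If $\gamma\ge\frac53$, we use $Q\ge F$ to get $F\le Cx^{(2\gamma-2)/(3\gamma-4)}$ at such points, and this exponent exceeds $\frac45$. If $\gamma<\frac53$, we use \eqref{QL} to get $F\le C\Lambda^{5-3\gamma}x^{(\gamma+1)/2}$. In both cases
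\[
A_t>0\quad\Longrightarrow\quad F\le C\Lambda^\nu x^{3/4},\qquad\nu=(5-3\gamma)_+<1 .
\]
Also $F(x,0)\le Cx$. For fixed $x$, the function $A(x,\cdot)$ can thus never exceed $C\Lambda^\nu x^{3/4}+\sup_s|\int_0^xu\,dx'|$. This proves \eqref{Fb} with $C\Lambda^\nu$ in place of $C$. By Lemma \ref{en}, $|\int_0^xu\,dx'|\le Cx^{1/2}$. Hence $\Lambda\le C\Lambda^\nu$, and so $\Lambda\le C$. Now \eqref{Qb} follows from \eqref{hat} and \eqref{QL}.
\end{proof}

To pass from averages to point values we use the positive part of $w$. It is initially bounded, since $q_0\to-\infty$ at the surface. For $p\ge2$, \eqref{weq} and Young's inequality give
\begin{equation}\label{wp}
(w_+^p)_t\le\gamma\theta|u|^p .
\end{equation}
Since $\sigma=Q+\int_0^xq\,dx'$ and $q\le w_++|u|$, we also have
\begin{equation}\label{sp}
\sigma\le Q+x^{1-1/p}\big(\|w_+\|_{L^p(0,x)}+\|u\|_{L^p(0,x)}\big).
\end{equation}

\begin{lema}\label{sig}
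We have $\sigma\le C$ on $[0,M]\times[0,T]$. If $r(x_1,t)\le R_1$ on $[0,T]$, then $\rho\le C(R_1)/r$ for $x\le x_1$.
\end{lema}
\begin{proof}
Let $W=1+\sup_t\|w_+\|_{L^2(0,x_1)}$. By \eqref{sp} and \eqref{Qb}, $\sigma\le CW\min(1,r)$ for $x\le x_1$. Consequently
\[
r^2\theta\le CW^{\gamma-1}\min(r^{4-2\gamma},r^{3-\gamma}).
\]
The minimum is bounded for $r\le R_1$, and it is bounded for all $r$ if $\gamma\ge2$. In either case \eqref{wp} and Lemma \ref{en} give $W^2\le C+CW^{\gamma-1}$. Since $\gamma<3$, this bounds $W$. We have proved the second assertion and, taking $x_1=M$, the first one for $\gamma\ge2$.

For $\gamma<2$, set
\[
S=-\int_x^Mw\,dx'=\sigma+2\int_x^M\frac{dx'}r-\int_x^Mu\,dx' .
\]
By Lemma \ref{en} and \eqref{Qb}, $|S-\sigma|\le C$ and $g\le C$. By \eqref{weq},
\[
S_t\le-r^2\rho^\gamma+\int_x^Mg\,dx'\le-r^{2-2\gamma}\sigma^\gamma+C\min(1,r^{-2}).
\]
Thus $S_t>0$ implies $\sigma^\gamma\le C\min(r^{2\gamma-2},r^{2\gamma-4})\le C$. Hence $S\le C$.
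\end{proof}

In particular, for every $x_1>0$,
\begin{equation}\label{out}
r^{-1}+\rho\le C(x_1)\qquad\text{for }x\ge x_1 .
\end{equation}
We turn to the center. Fix $x_1\in(0,M)$ and put
\[
N^4=1+\sup_{t\le T}\int_0^{x_1}u^4dx+\int_0^T\!\!\int_0^{x_1}\frac{u^4}{r^2}\,dx\,dt,\qquad
H=\sup_{x\le x_1,\ t\le T}r\theta .
\]
Let $\varphi(x)$ be smooth, with $0\le\varphi\le1$ and $\varphi=1$ on $[0,x_1]$. Multiplying \eqref{cons} by $\varphi^2u^3$ gives
\begin{align*}
\frac14\frac d{dt}\int_0^M\varphi^2u^4dx&+\int_0^M\varphi^2\Big(3u^2u_r^2+\frac{2u^4}{r^2}\Big)dx\\
&=\int_0^M\Big[\varphi^2\Big(3\theta u^2u_r+\frac{2\theta u^3}r-\frac{xu^3}{r^2}\Big)+2\varphi\varphi_x\sigma(\theta-u_r)u^3\Big]dx .
\end{align*}
By Young's inequality, Lemma \ref{sig} and \eqref{out},
\begin{equation}\label{L4}
\begin{aligned}
\frac14\frac d{dt}\int_0^M\varphi^2u^4dx&+\int_0^M\frac{\varphi^2u^4}{r^2}\,dx\\
&\le C(1+H^2)D+C(x_1)\int_{x_1}^M(\varphi^2u^2+\varphi_x^2u^4)\,dx .
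\end{aligned}
\end{equation}

\begin{prop}\label{core}
Suppose that $r(x_1,t)\le R_1$ on $[0,T]$ and that $N^4\le C_1(1+H^2)$. Then, with $C=C(x_1,R_1,C_1)$,
\[
N+H+\sup_{t\le T}\big(\|\rho\|_{L^\infty(0,x_1)}+\|q_+\|_{L^4(0,x_1)}\big)\le C .
\]
\end{prop}
\begin{proof}
By Lemma \ref{sig}, $r^2\theta\le C$ for $x\le x_1$. So \eqref{wp} gives $\|w_+\|_{L^4(0,x_1)}\le CN$. By \eqref{Fb}, $F\le CNx^{3/4}$ for $x\le x_1$. Then \eqref{hat} yields $-(\hat\rho^{1/4})_r\le CNr^{-3/4}$, and hence
\begin{equation}\label{hath}
\hat\rho^{1/4}(r)\le\hat\rho^{1/4}(\ell)+CN\ell^{1/4}\qquad\text{for }0\le r\le\ell\le r(x_1,t).
\end{equation}
Take $\ell=cN^{-2}$, which is allowed by \eqref{out}. Using also $\hat\rho\le C/r$, we get $\hat\rho\le CN^2$ at all radii. Now \eqref{sp} and \eqref{hat} give, for $x\le x_1$,
\[
\rho\le\hat\rho+CN\hat\rho^{1/2}(r\hat\rho)^{1/4}\le CN^2 .
\]
Since $r\rho\le C$ and $r\le R_1$, it follows that $H\le CN^{2(\gamma-2)_+}$. Therefore $N^4\le C+CN^{4(\gamma-2)_+}$. This bounds $N$ because $\gamma<3$, and the other bounds follow.
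\end{proof}

\begin{prop}\label{inf}
If $T^*<\infty$, then on $[0,R_0)\times[0,T^*)$,
\[
|u|+|f|+|q-q_0|+J+J^{-1}+\eta_y+\eta_y^{-1}\le C(T^*).
\]
\end{prop}
\begin{proof}
In this proof the constants may depend on $T^*$. Take $x_1=M/2$. Lemma \ref{en} bounds $\|r\|_{L^2(0,M)}$, and hence $r(x_1,t)$. Inequality \eqref{L4} with $\varphi\equiv1$ gives $N^4\le C(1+H^2)$. By Proposition \ref{core} and \eqref{out}, $\rho\le C$ everywhere.

At a positive maximum of $u$ we have $L(\zeta)u\le0$. This remains true at $y=R_0$, where $u_y=0$, $u_{yy}\le0$ and $q_0u_y=nu_{yy}$. The same applies to $-u$. Thus, with
\[
U(t)=1+\|u_0\|_\X+\int_0^t\|f\|_\X\,ds,
\]
the maximum principle and \eqref{weq} give $|u|\le U$ and $|q-q_0|\le2U$.

Choose $d_0\in(0,R_0)$ such that $\rho_0'<0$ for $0<d\le d_0$. In this layer, $\rho_x=q/r^2$ implies
\begin{equation}\label{up}
\rho\le C\int_x^M(|q_0|+U)\,dx'\le C\rho_0(1+Ud).
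\end{equation}
If $d\le\min(d_0,1/U)$, then \eqref{up} gives $\theta/d\le C$. Otherwise $\theta/d\le CU$, because $\theta\le C$. Hence
\[
|f|\le C\theta/d+C\theta U+g\le CU,
\]
and Gronwall's inequality bounds $U$.

It follows that $R(t)\le C$, and that $-q\ge|q_0|/2$ in a layer $d\le d_1\le d_0$. There we have $\rho=-\int_x^Mqr^{-2}dx'\ge c\rho_0$. For $d\ge d_1$, the bounds on $q=(\log\rho)_r$ and on $R$ give $\rho\ge c$. Together with \eqref{up}, this bounds $J$ and $J^{-1}$. Finally, the identities
\begin{equation}\label{etaJ}
(\eta/y)^3=3\int_0^1J(sy)s^2\,ds,\qquad\eta_y=J\,(y/\eta)^2
\end{equation}
bound $\eta_y$ and $\eta_y^{-1}$.
\end{proof}

\subsection{A priori estimates: higher-order estimates}
\begin{prop}\label{high}
If $T^*<\infty$, then $\sup_{t<T^*}(\|\zeta\|_\Y+\|u\|_\Y)<\infty$.
\end{prop}
\begin{proof}
We first bound $\zeta$. For $d\ge d_0$, \eqref{qJ} bounds $J$ in $C^1$, and then \eqref{etaJ} bounds $\eta$ in $C^2$. For $d\le d_0$, \eqref{qJ} gives
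\[
\zeta_{yy}=\eta_y|q_0|\zeta_y+O(1).
\]
So the derivative of $|\zeta_y|$ with respect to $d$ is at most $C$. Since $\zeta_y=0$ at $d=0$, we get $|\zeta_y|\le Cd$, and therefore $|\zeta_{yy}|\le C$. Thus $\|\zeta\|_\Y\le C$. As $\zeta_t=u$ is bounded, interpolation gives
\begin{equation}\label{C1}
\|\zeta(t)-\zeta(s)\|_{C^1}\le C|t-s|^{1/2}.
\end{equation}

Lemmas \ref{ST} and \ref{sect} now apply to $\eta_y^{-2}A_0$, uniformly for $T<T^*$. Its evolution operator satisfies, for $s<t'<t$,
\[
\|\mathcal U(t,s)\|_{\X\to C^1}\le\frac C{(t-s)^{1/2}},\qquad
\|\mathcal U(t,s)-\mathcal U(t',s)\|_{\X\to\X}\le C\Big(\frac{t-t'}{t'-s}\Big)^{1/2}.
\]
Apply Duhamel's formula with source $Bu+f$. The first bound and the singular Gronwall inequality give $\|u\|_{C^1}\le C$. The second then shows that $u$ is uniformly $C^{1/2}$ in time with values in $\X$. By \eqref{weq}, so is $q-q_0$.

Identity \eqref{qJ} can be written as
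\[
A_0\zeta=\eta_y^2(q_0-q)-q_0\zeta_y^2-\frac{2y^2}\eta\big[(\zeta/y)_y\big]^2 .
\]
The functions $q_0\zeta_y$ and $(\zeta/y)_y$ are bounded. By \eqref{C1}, the functions $\zeta_y$, $y(\zeta/y)_y$ and $y/\eta$ are $C^{1/2}$ in time. Factoring differences of squares, we see that the right side is $C^{1/2}$ in time with values in $\X$. By \eqref{ell}, $\zeta$ is $C^{1/2}$ in time with values in $\Y$. Lemma \ref{ST}, applied now to $L(\zeta)$ and $f(\zeta)$, bounds $\|u\|_\Y$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
If $T^*<\infty$, Proposition \ref{high} and Lemma \ref{loc} extend the solution beyond $T^*$. Hence $T^*=\infty$. The bounds for $\rho/\rho_0=J^{-1}$ hold because $J$ is continuous and positive. At $y=R_0$ we have $\eta_y=1$ and $J=(R/R_0)^2$. The formula for $\theta_r$ then follows from $\theta=\theta_0J^{1-\gamma}$. \qed

\section{The final state}
Lemmas \ref{en}--\ref{sig} and \eqref{out} hold on $[0,\infty)$. We call a label $x\in(0,M)$ \emph{good} if $\int_0^\infty(u/r)^2(x,t)\,dt<\infty$. Almost every label is good.

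\subsection{Identification of the limit points}
Set
\[
V(x,t)=\int_x^M\frac u{r^2}\,dx',\qquad\Pi(x,t)=\int_x^M\frac{x'}{r^4}\,dx' .
\]

\begin{lema}\label{weak}
For each $x_0>0$, $u/r^2\rightharpoonup0$ in $L^2(x_0,M)$ as $t\to\infty$. In particular, $V(x,t)\to0$ for each $x>0$.
\end{lema}
\begin{proof}
For $\phi\in C_c^\infty(0,M)$, let $I(t)=\int_0^M\phi ur^{-2}dx$. Then $I^2\le CD$. By \eqref{test}, Lemma \ref{sig} and \eqref{out}, $|I'|\le C(1+D)$. So $I$ is square integrable and uniformly continuous, and it tends to zero. Since $u/r^2$ is bounded in $L^2(x_0,M)$, the lemma follows by density.
\end{proof}

\begin{prop}\label{lim}
Every sequence $t_j\to\infty$ has a subsequence with the following property. For some $a\in[0,M]$,
\[
r(x,t_j)\to\bar r_a(x)\quad(0<x<a),\qquad r(x,t_j)\to\infty\quad(a<x\le M),
\]
and $\rho(x,t_j)\to\bar\rho_a(\bar r_a(x))$ for good $x<a$.
\end{prop}
We call $a$ a \emph{limit mass}.
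\begin{proof}
By Helly's theorem, we may assume that $r(x,t_j)\to\bar r(x)\in[c\sqrt x,\infty]$ for every $x\in(0,M)$. Let $a$ be the length of the interval on which $\bar r$ is finite. For good $x$, $r(x,t_j+s)/r(x,t_j)\to1$ locally uniformly in $s$. By dominated convergence,
\[
\Pi(x,t_j+s)\to\bar\Pi(x):=\int_x^Mx'\bar r^{-4}\,dx' .
\]

Taking $\psi=r^{-2}$ in \eqref{test} gives
\begin{equation}\label{ode}
(\rho-V)_t=\Pi-\rho^\gamma-\frac{2\rho u}r+2\int_x^M\Big(u^2-u_r+\frac ur\Big)\frac{dx'}{r^3}.
\end{equation}
Fix a good $x$. After translation by $t_j$, the last two terms tend to zero in $L^1_{\rm loc}(\R)$. By \eqref{out} and Lemma \ref{weak}, the functions $\rho(x,t_j+\cdot)$ are relatively compact for local uniform convergence. Each limit is a bounded nonnegative solution of $Y'=\bar\Pi(x)-Y^\gamma$ on all of $\R$. The only such solution is the constant one. Hence
\begin{equation}\label{rholim}
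\rho(x,t_j+s)\to\bar\Pi(x)^{1/\gamma}.
\end{equation}

Suppose that $a>0$. We must rule out gaps and a central cavity in the limit. Use \eqref{test} with $x=0$ and $\psi=\Psi(r)/r^2$, where $\Psi\in C_c^\infty(0,\infty)$. Integrate against a smooth time cutoff supported in $(t_j,t_j+1)$. All terms that contain $u$ are bounded by $C(\sqrt D+D)$. On the support of $\Psi$, $\theta$ is bounded by Lemma \ref{sig}. In the limit we obtain
\[
\int_0^a\frac{\bar\Pi^{1-1/\gamma}}{\bar r^2}\Psi'(\bar r)\,dx=\int_0^a\frac x{\bar r^4}\Psi(\bar r)\,dx=\int_0^\infty\Psi'(s)P(s)\,ds,
\]
where $P(s)=\int_{\{\bar r>s\}}x\bar r^{-4}dx$. Thus the image under $\bar r$ of the measure $\bar\Pi^{1-1/\gamma}\bar r^{-2}dx$ on $(0,a)$ is $(P(s)+\text{const})\,ds$. The constant is zero, since this image and $P\,ds$ are both finite on $[1,\infty)$.

The image has no atoms, and $\bar\Pi>0$ on $(0,a)$. So $\bar r$ is strictly increasing there, and $P(\bar r(x))=\bar\Pi(x)$. Consequently the image of $dx$ is $\varrho s^2ds$, with $\varrho=P^{1/\gamma}$. Let $\bar m(s)=\int_0^s\varrho\xi^2d\xi$. Then $\bar m(\bar r(x))=x$, and the definition of $P$ becomes
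\[
\varrho^\gamma(s)=\int_s^\infty\frac{\varrho\,\bar m}{\xi^2}\,d\xi .
\]
This is the hydrostatic equation. By \eqref{Qb}, $\bar m\le Cs^2$, so $\varrho^{\gamma-1}$ is Lipschitz up to the center. Hence $\varrho$ is a Lane--Emden density of mass $a$. That is, $\varrho=\bar\rho_a$ and $\bar r=\bar r_a$. The last assertion is \eqref{rholim}.
\end{proof}

\subsection{The mass of a thin atmosphere}
For $t\ge1$ let
\[
D^\sharp(t)=D(t-1)+D(t)+\int_{t-1}^tD\,ds .
\]
This function is integrable on $(1,\infty)$.

\begin{lema}\label{atm}
For all $x_0>0$ and $\ell>0$ there is an $\varepsilon>0$ with the following property. If $t\ge1$, $m(\ell,t)\ge x_0$ and $m(2\ell,t)-m(\ell,t)\le\varepsilon$, then
\[
m(3\ell,t)-m(2\ell,t)\le\varepsilon^{-1}D^\sharp(t).
\]
\end{lema}
\begin{proof}
Let $x_i=m(i\ell,t)$ for $i=1,2,3$, and let $\delta=x_3-x_2$. Suppose that $D^\sharp(t)<\varepsilon\delta$. We show that the weight of the upper layer compresses the layer $[x_1,x_2]$ to a thickness less than $\ell$, which is absurd. Throughout the proof, $s\in[t-1,t]$ and $x\in[x_1,x_2]$. The constants may depend on $x_0$ and $\ell$, but not on $\varepsilon$ or $t$.

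\emph{Step 1: the overlying mass stays in place.} Every label at most $x_2+\delta/2$ remains in $r\le4\ell$. Otherwise all labels in $[x_2+\delta/2,x_3]$ would travel from $r>4\ell$ to $r\le3\ell$, and this would give $\int_{t-1}^tD\,ds\ge\delta\log^2(4/3)$.

Let $\varphi(r)$ be smooth and nonincreasing, with $\varphi=1$ on $[0,4\ell]$ and $\varphi=0$ on $[5\ell,\infty)$. Put
\[
\omega(s)=\int_x^M\varphi(r(x',s))^2\,dx',\qquad\omega=\omega(t)\ge x_3-x\ge\delta .
\]
Since $|\omega'(s)|\le C\sqrt{\omega(s)D(s)}$, we have $\omega/2\le\omega(s)\le2\omega$ when $\varepsilon$ is small.

\emph{Step 2: a lower bound for the stress.} By averaging, there is a label $x_*\in(x,x+\sqrt\varepsilon\,\delta)$ with $\int_{t-1}^t(u/r)^2(x_*,s)\,ds\le1$. Its radius $b(s)=r(x_*,s)$ satisfies $c\le b\le4\ell$ and $\|b'\|_{L^2(t-1,t)}\le C$. Define the continuous test function
\[
\psi=1\quad\text{on }[x,x_*],\qquad\psi=\frac{b^2\varphi(r)^2}{r^2}\quad\text{on }[x_*,M].
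\]
Then $\psi g\ge c\varphi^2$. On $[x,x_*]$, the term $2\theta/r$ is bounded by \eqref{out}. On $[x_*,M]$ we have
\[
\psi_r+2\psi/r\le0,\qquad\psi+|\psi_r|\le C\varphi,\qquad|\psi_t|\le C\varphi(|u|+|b'|).
\]
The first inequality says that the pressure terms in \eqref{test} have a good sign there. With $\mathcal V=\int_x^M\psi u\,dx'$, identity \eqref{test} therefore gives
\begin{equation}\label{stress}
(\sigma_t+\theta\sigma)(x,s)\ge\mathcal V'+c\omega-C\Big(\sqrt\varepsilon\,\delta+(1+|b'|)\sqrt{\omega D}+D\Big),
\end{equation}
and $|\mathcal V|\le C\sqrt{\omega D}$.

Multiply \eqref{stress} by $\exp(-\int_s^t\theta)$. This factor lies in $[c,1]$ and has a bounded derivative. Integrate over $[t-1,t]$, and integrate the term $\mathcal V'$ by parts. Since $D^\sharp(t)\le\varepsilon\omega$, every term on the right other than $c\omega$ contributes $O(\sqrt\varepsilon\,\omega)$. We also have $\sigma(x,s)=\sigma(x,t)\exp\int_s^tu_r$. For small $\varepsilon$ we conclude that
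\begin{equation}\label{key}
c\omega\le\sigma(x,t)\Big(1-\exp\Big(-\int_{t-1}^t(\theta-u_r)(x,s)\,ds\Big)\Big).
\end{equation}

\emph{Step 3: the thickness of the layer.} Let $h(x)=\int_{t-1}^t|u_r(x,s)|\,ds$, so that $\int_{x_1}^{x_2}h^2dx\le\varepsilon\delta$. If $h(x)\le1$, then $\theta(x,s)\le C\sigma(x,t)^{\gamma-1}$. If $h(x)>1$, the last factor in \eqref{key} is less than $h(x)$. In both cases $c\omega\le C\sigma^\gamma+h\sigma$ at time $t$. Since $\omega\ge x_3-x$, this implies
\[
\frac1{\sigma(x,t)}\le\frac C{(x_3-x)^{1/\gamma}}+\frac{Ch(x)}{x_3-x}.
\]
Now $r_x=1/\sigma$ and $x_3-x=x_2-x+\delta$. By the Cauchy--Schwarz inequality,
\[
\ell=\int_{x_1}^{x_2}\frac{dx}{\sigma(x,t)}\le C\varepsilon^{1-1/\gamma}+C(\varepsilon\delta)^{1/2}\delta^{-1/2}.
\]
This is impossible for small $\varepsilon$.
\end{proof}

\begin{prop}\label{uniq}
There is only one limit mass.
\end{prop}
\begin{proof}
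Suppose that $a_1<a_2$ are limit masses. Fix $a\in(a_1,a_2)$ and $\ell>\max_{a\le a'\le M}\bar R_{a'}$. Take $\varepsilon$ from Lemma \ref{atm} with $x_0=a/2$. Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $[0,2\ell]$ and $\chi=0$ on $[3\ell,\infty)$. Set $I(t)=\int_0^M\chi(r)\,dx$. Along a sequence with limit mass $a'$, the limit of $I$ is at most $a'$, and it equals $a'$ if $a'\ge a$.

The hypotheses of Lemma \ref{atm} hold for all large $t$ with $I(t)\ge a$. Indeed, any sequence of such times tending to infinity has a subsequence with limit mass $a'\ge a$. Along it, both $m(\ell,t)$ and $m(2\ell,t)$ tend to $a'$. For these $t$ we therefore have
\[
|I'(t)|\le C\big(m(3\ell,t)-m(2\ell,t)\big)^{1/2}D(t)^{1/2}\le CD^\sharp(t).
\]
The right side is integrable, and $I$ comes arbitrarily close to $a_2>a$ at arbitrarily large times. Hence $I(t)>a$ for all large $t$. This contradicts the existence of the limit mass $a_1$.
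\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Let $M_\infty$ be the limit mass. Write $\bar\rho=\bar\rho_{M_\infty}$ and $\bar r=\bar r_{M_\infty}$. Propositions \ref{lim} and \ref{uniq} prove (i). They also show that $\rho(x,t)\to\bar\rho(\bar r(x))$ for good $x<M_\infty$. For $x>M_\infty$, $\rho(x,t)\to0$ by Lemma \ref{sig}.

\medskip\noindent\emph{Proof of (ii).} Let $1<p<\gamma$. By Lemma \ref{en}, $\rho^{p-1}$ is uniformly integrable on $(0,M)$. Therefore
\[
\int_0^\infty\rho^pr^2\,dr=\int_0^M\rho^{p-1}dx\to\int_0^\infty\bar\rho^pr^2\,dr .
\]
By (i), $\rho\rightharpoonup\bar\rho$ in $L^p(\R^3)$. Weak convergence and convergence of the norms give (ii).

\medskip\noindent\emph{Proof of (iii).} We use a convex function of $r/t$, a device from scattering theory; see Graf \cite{Gr}. Let $\Psi$ be smooth and convex on $[0,\infty)$, zero near $0$ and affine near $\infty$. For $t_0\ge1$, set $\tau=t+t_0$, $z=r/\tau$ and $I(t)=\tau\int_0^M\Psi(z)\,dx$. Then
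\[
I'=\int_0^M\big(\Psi-z\Psi'+u\Psi'\big)\,dx
\]
is bounded. By \eqref{cons}, and since $r\ge c\tau$ on the support of $\Psi'$,
\begin{align*}
I''&=\int_0^M\Big[\frac{\Psi''}\tau\big((u-z)^2+\theta-u_r\big)+\Psi'\Big(\frac{2\theta}r-\frac{2u}{r^2}-g\Big)\Big]dx\\
&\ge-C\tau^{-1}\sqrt D-C\tau^{-2}.
\end{align*}
Consequently
\begin{equation}\label{graf}
I'(t)\ge I'(s)-C(s+t_0)^{-1/2}\qquad(t\ge s\ge0),
\end{equation}
where $C$ depends only on $\Psi$, $\gamma$ and upper bounds for $M$ and $E_0$. So $I'$ has a limit, and $\int_0^M\Psi(z)\,dx=I/\tau$ has the same limit.

By uniform approximation, $\int_0^M(z-k)_+dx$ converges for every $k>0$. The functions $z(\cdot,t)$ are nondecreasing and bounded in $L^2$, so they are relatively compact in $L^1$. Any two limit points have the same distribution function. Being nondecreasing, they coincide almost everywhere. This defines $v_\infty$.

In \eqref{eneq}, we apply Fatou's lemma to $\theta$, and dominated convergence to $x/r\le C\sqrt x$. This gives
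\[
\limsup_{t\to\infty}\frac12\int_0^Mu^2dx\le E_0-\bar E_{M_\infty}.
\]
Since $\|r(t)\|_{L^2}\le C+\int_0^t\|u\|_{L^2}ds$, inequality \eqref{finalE} follows.

\medskip\noindent\emph{Proof of (iv).} Fix $0<x_1<x_2<x_3<M_\infty$ with $x_3$ good. By (i), $r\le C$ for $x\le x_3$ and all $t$.

We first bound $\sigma$ from below for $x\in[x_1,x_2]$. Set
\[
Z(x,t)=\sigma(x,t)-\sigma(x_3,t)+\lim_{s\to\infty}\sigma(x_3,s)-\int_x^{x_3}u\,dx' .
\]
By Lemma \ref{weak} and (i), $Z-\sigma\to0$ uniformly in $x$. Integrating \eqref{cons} over $(x,x_3)$ gives
\[
Z_t+\theta\sigma=(\theta\sigma)(x_3,t)+\int_x^{x_3}\Big(g-\frac{2\theta}r\Big)dx'+O(\sqrt D).
\]
By dominated convergence and the hydrostatic equation, the sum of the first two terms on the right tends uniformly to $\bar r(x)^2\bar\rho^\gamma(\bar r(x))$. This limit has a positive minimum on $[x_1,x_2]$. Since $\theta\le C$, we get $Z_t+CZ\ge c-C\sqrt D$ for large $t$. It follows that $\sigma\ge c$ on $[x_1,x_2]\times[0,\infty)$.

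As $u_x=u_r/\sigma$, the one-dimensional Sobolev inequality now gives $u^2\le CD$ on $[x_1,x_2]$. Hence $\int_{x_1}^{x_2}(u^2+u^4)\,dx\le CD$. Choose $\varphi$ in \eqref{L4} to vanish on $[x_2,M]$. The right side of \eqref{L4} is then at most $C(1+H^2)D$. So Proposition \ref{core} applies with constants independent of $T$. Together with \eqref{out}, it bounds $\rho$ for all time, and (ii) extends to all finite $p>1$ by interpolation.

By \eqref{L4}, the function $\int_0^M\varphi^2u^4dx$ is integrable in time, and its derivative is at most $CD$. Thus
\begin{equation}\label{u4}
\int_0^{x_1}u^4\,dx\to0 .
\end{equation}

Finally, we regard $\rho$ as a function of the radius. For $r\le r'\le r(x_1,t)$, H\"older's inequality gives
\begin{equation}\label{one}
\rho(r')-\rho(r)\le\int_r^{r'}\rho q_+\,ds\le C\|q_+\|_{L^4(0,x_1)}\Big(\int_r^{r'}s^{-2/3}ds\Big)^{3/4}\le C(r'-r)^{1/4}.
\end{equation}
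Since $\rho$ is bounded, (ii) implies $\rho\to\bar\rho$ in $L^1_{\rm loc}([0,\infty);dr)$. Let $R'<\bar r(x_1)$, let $r\le R'$, and let $h>0$ be small. Up to an error $Ch^{1/4}$, \eqref{one} bounds $\rho(r)$ from below by its mean over $(r,r+h)$. If $r\ge h$, it also bounds $\rho(r)$ from above by its mean over $(r-h,r)$. If $r\le h$, then \eqref{one} and \eqref{hath} give
\[
\rho(r)\le\rho(0)+Ch^{1/4}=\hat\rho(0)+Ch^{1/4}\le\hat\rho(h)+Ch^{1/4}.
\]
Letting $t\to\infty$ and then $h\to0$, we obtain $\rho\to\bar\rho$ uniformly on $[0,R']$. In particular, $\rho\ge c$ there for large $t$, and \eqref{u4} gives $\mathbf u\to0$ in $L^4(B_{R'})$. Since $x_1<M_\infty$ was arbitrary, (iv) is proved. \qed

\subsection{Proof of Theorem \ref{T3}}
We surround the star $\bar\rho_1$ with a dilute envelope that moves outward. Fix a small $\varepsilon>0$. For large $t_0$, choose admissible data with $R_0=3t_0$ and the following properties:
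\begin{itemize}
\item $\bar\rho_1\le\rho_0\le\bar\rho_1+1$ and $M\le1+2\varepsilon$;
\item the mass in $t_0\le r\le2t_0$ is at most $\varepsilon/8$, and the mass in $r\ge2t_0$ equals $\varepsilon$;
\item $0\le u_0\le3$, with $u_0=0$ for $r\le t_0$ and $u_0=3$ for $r\ge2t_0$.
\end{itemize}
The added mass lowers the gravitational energy, and it raises the kinetic and internal energies by at most $C\varepsilon$. Hence $E_0\le-e_\gamma+C\varepsilon<0$. By Theorem \ref{T2}(iii), $M_\infty>0$.

In \eqref{graf}, take $\Psi=0$ on $[0,1]$ and $\Psi'=1$ on $[2,\infty)$. Then $\Psi-z\Psi'\ge-2$, so $I'(0)\ge\varepsilon-\varepsilon/4$. The constant in \eqref{graf} does not depend on $t_0$. For large $t_0$ we thus have $I'(t)\ge\varepsilon/2$ for all $t$. Therefore $\int_0^M\Psi(v_\infty)\,dx\ge\varepsilon/2$. Since $v_\infty=0$ on $(0,M_\infty)$, we conclude that $M_\infty<M$. \qed

\end{document}
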